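\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\operatorname{Dom}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{\bf On the global stability of parallel shear flows\\ beyond the energy threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The energy method shows that plane Couette flow, plane Poiseuille flow and pipe flow attract all perturbations when the Reynolds number lies below a threshold $R_E$. We prove that this threshold is never sharp. For each of these flows there exists $\delta>0$ such that all three-dimensional perturbations of finite energy, however large, decay exponentially for $R\le R_E+\delta$. The margin and the decay rate do not depend on the periods of the perturbation, and they remain valid in the infinite channel and pipe. The proof solves Lyapunov's equation for the linearized flow and restricts the solution to a finite-dimensional space of modes. The resulting quadratic form controls the regions where the perturbation is small, and a local mean flow controls the rest. We do not compute $\delta$.
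\end{abstract}

\section{Introduction}

A steady flow is called {\bf globally stable} if every perturbation dies out, regardless of its size. The standard way to prove this goes back to Reynolds and Orr \cite{Reynolds,Orr} and was put in its modern form by Serrin \cite{Serrin}. One checks that the kinetic energy of the perturbation decreases. Since the nonlinear terms conserve energy, this is a condition on a quadratic form, and it holds precisely when the Reynolds number $R$ is below the {\bf energy threshold} $R_E$. Does global stability persist past this point?

If the linearized operator is self-adjoint, it does not. A perturbation whose energy grows then produces an unstable eigenvalue. B\'enard convection is the classical example, see \cite{JosephBook}.

For shear flows the linearization is far from self-adjoint, and a large gap opens. Plane Couette flow has $R_E\approx 20.66$. It is linearly stable for every $R$ \cite{Romanov}, and other steady states have been found only for $R>127$ \cite{Nagata,Waleffe}. It is nevertheless hard to exploit this gap, as the system
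$$
\dot v=\eps v-w+vm\,,\qquad \dot w=v-w\,,\qquad \dot m=-m-v^2
$$
illustrates. Its energy satisfies
$$
\frac12\frac{d}{dt}(v^2+w^2+m^2)=\eps v^2-w^2-m^2\,,
$$
so the energy method stops at $\eps=0$, while the origin is linearly stable for $\eps<1$. One may add to the energy a small multiple of $-vw$ or of $m$, since both derivatives
$$
\frac{d}{dt}(-vw)=-v^2+w^2+(1-\eps)vw-vwm\,,\qquad \frac{d}{dt}m=-v^2-m
$$
contain the missing term $-v^2$. But the first correction fails far from the origin because of its cubic term, and the second fails near the origin because of its linear term. In a long channel there is an additional obstacle: a perturbation can be small in one place and large in another.

We consider flows $U(y)e_1$ in a domain with coordinates $(x,y)\in\RR^d\times\Sigma$, in three geometries:
\begin{itemize}
\item the {\bf channel}, where $d=2$ and $\Sigma=(-1,1)$;
\item the {\bf pipe}, where $d=1$, $\Sigma$ is the unit disc, and $U$ is radial;
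\item the {\bf two-dimensional channel}, where $d=1$ and $\Sigma=(-1,1)$.
\end{itemize}
Throughout, $U$ is smooth on $\overline\Sigma$, and its normal derivative is non-zero on at least one wall. This covers plane Couette flow $U=y$, plane Poiseuille flow $U=1-y^2$, and pipe flow $U=1-|y|^2$. With $\nu=1/R$, a perturbation $u$ solves
\begin{equation}\label{eq:NS}
\partial_tu+U\partial_1u+(u\cdot\nabla U)e_1+(u\cdot\nabla)u+\nabla p=\nu\Delta u\,,\qquad \nabla\cdot u=0\,,
\end{equation}
and vanishes on the walls. We let $x$ range over $X=\RR^d/\Lambda$, where $\Lambda$ is an arbitrary discrete subgroup of $\RR^d$. Thus $u$ may be periodic with any periods, or square integrable in some or all of the unbounded directions. The threshold $R_E$ is the largest Reynolds number for which the energy is non-increasing for all choices of $\Lambda$.

The values of $R_E$ for three-dimensional perturbations of the three classical flows were found in the 1960s by Joseph \cite{Joseph}, Busse \cite{Busse69}, and Joseph and Carmi \cite{JosephCarmi}. Later work has gone beyond $R_E$ by restricting the perturbation. Generalized quadratic energies apply to perturbations that are small or independent of one coordinate \cite{JosephBook,GaldiPadula}. In particular, Kaiser, Tilgner and von Wahl \cite{KTW} obtained explicit stability balls for plane Couette flow up to $R\approx44.3$. Goulart and Chernyshenko \cite{GC} proposed to search by computer for polynomial Lyapunov functionals that depend on the energy and on finitely many modes; see also \cite{Huang}. With this approach, Fuentes, Goluskin and Chernyshenko \cite{FGC} verified global stability above the energy threshold for two-dimensional Couette flow with certain fixed periods. For three-dimensional perturbations of unrestricted size and period, we know of no proof of stability at any Reynolds number above $R_E$, for any of these flows.

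Our main result, Proposition~\ref{prop:main}, provides such a proof. It states that there exist constants $\delta,\gamma>0$, depending only on $\Sigma$ and $U$, such that every weak solution of Eq.~(\ref{eq:NS}) satisfies
\begin{equation}\label{eq:main}
\|u(t)\|_{L^2}^2\le 3e^{-\gamma t}\|u(0)\|^2_{L^2}\qquad\mbox{whenever}\quad R\le R_E+\delta\,.
\end{equation}
There is no condition on the size of $u(0)$ or on $\Lambda$. The result is qualitative: the margin $\delta$ comes from compactness arguments, and we expect the value given by the proof to be very small. For the two-dimensional boxes treated in \cite{FGC}, the computations there give much better numbers.

The proof starts from the method that Burchard and Chugunova \cite{BC} used to compute the instability index of a thin-film operator. They attach a quadratic form to a non-selfadjoint operator through Lyapunov's equation, and then reduce to finitely many modes, because the leading derivative fixes the sign on all the others. We do this at $R=R_E$ for each wave vector. The outcome is a finite family $\xi(x)$ of local averages of $u$ such that $\int|\xi|^2dx$ decreases along the linearized flow on those modes where the energy is stationary. This takes the place of $-vw$ in the example. The place of $m$ is taken by a local mean flow $m(x)$, a localized form of the background flow of Hopf \cite{Hopf} and of Doering and Constantin \cite{DC}. We combine the two in the functional
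\begin{equation}\label{eq:V}
{\cal V}(u)=\frac12\|u\|^2+\eps_0\int_X\Bigl\{2\sqrt{1+|\xi|^2}-2+M\theta(a)\,m\Bigr\}\,dx\,,
\end{equation}
where $a(x)$ is a local amplitude and $\theta$ switches from $0$ to $1$ as $a$ increases. Correcting the energy by a function of a few modes is the idea of \cite{GC}. The new feature is that the correction is local in $x$ and grows only linearly. Its derivative is therefore controlled by the energy, uniformly in the amplitude and in the size of the domain.

Ducts without rotational symmetry are not covered, because our estimate for long waves uses the symmetry. It would be interesting to treat them as well.

\section{Lyapunov's equation}
\label{sec:Lyap}

Let $L$ be an operator on a Hilbert space $H$. The energy method asks whether $L^*+L$ is negative. {\bf Lyapunov's equation}
\begin{equation}\label{eq:Lyap}
L^*Q+QL=-I
\end{equation}
asks instead for a quadratic form $Q$ that is adapted to $L$. Under suitable hypotheses, the number of negative directions of $Q$ equals the number of unstable eigenvalues of $L$. This is a theorem of Taussky \cite{Taussky} for matrices; its extension to unbounded operators by Belonosov is reviewed in \cite{BC}. We need only the case where both numbers are zero, see \cite{Datko}.

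\begin{theorem}[Lyapunov, Datko]\label{thm:Lyap}
Assume that $L$ generates an analytic semigroup, has compact resolvent, and has all its eigenvalues in the open left half plane. Then $Q=\int_0^\infty e^{tL^*}e^{tL}\,dt$ is a bounded non-negative operator, and it solves Eq.~(\ref{eq:Lyap}) in the sense that
$$
2\Re\langle QL\phi,\phi\rangle=-\|\phi\|^2\qquad\mbox{for all }\phi\in\Dom(L)\,.
$$
\end{theorem}

At the energy threshold, $L^*+L$ is non-positive and has a finite-dimensional kernel. As in the theory of hypocoercivity \cite{Villani}, the energy has to be corrected only on this kernel. A finite part of $Q$ suffices for that purpose.

\begin{lemma}[Compression of $Q$]\label{lem:compress}
Let $L$ be as in Theorem~\ref{thm:Lyap}, and let $Z\subset\Dom(L)$ be a finite-dimensional subspace. There exist $f_1,\dots,f_J\in Z+LZ$ such that
$$
2\Re\sum_{j}\langle L\phi,f_j\rangle\overline{\langle\phi,f_j\rangle}=-\|\phi\|^2\qquad\mbox{for all }\phi\in Z\,.
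$$
\end{lemma}

\begin{proof}
The form $\langle Qf,g\rangle$ is non-negative on the finite-dimensional space $Z+LZ$. It can therefore be written there as $\sum_j\langle f,f_j\rangle\overline{\langle g,f_j\rangle}$. Take $f=L\phi$ and $g=\phi$.
\end{proof}

\section{Spaces and norms}
\label{sec:spaces}

We write $\|\cdot\|$ for the $L^2$-norm on $X\times\Sigma$, on $X$, or on $\Sigma$, according to the context. Functions on $X$ are identified with $\Lambda$-periodic functions on $\RR^d$, and $*$ denotes convolution with a kernel on $\RR^d$. Young's inequality then holds with the $L^1(\RR^d)$-norm of the kernel. Constants may depend on $\Sigma$ and $U$, but {\em never on $\Lambda$ or $u$}. We denote by $c_P>0$ the Poincar\'e constant in $\|\nabla_yf\|^2\ge c_P\|f\|^2$ for $f\in H^1_0(\Sigma)$.

For a wave vector $k\in\RR^d$, set $\nabla_k=(ik,\nabla_y)$. Let $V_k$ be the space of complex vector fields $\phi\in H^1_0(\Sigma)$ with $\nabla_k\cdot\phi=0$, and let $H_k$ be its closure in $L^2$. The energy threshold is $R_E=1/\nu_E$, where
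$$
\nu_E=\sup_{k\in\RR^d}\ \sup_{0\ne\phi\in V_k}\frac{-\Re\int_\Sigma\bar\phi_1\,\phi\cdot\nabla U\,dy}{\|\nabla_k\phi\|^2}\,.
$$
It is classical that $0<\nu_E<\infty$, see \cite{JosephBook}. We define, for all fields in $H^1_0$,
$$
D_k(\phi)=\nu_E\|\nabla_k\phi\|^2+\Re\int_\Sigma\bar\phi_1\,\phi\cdot\nabla U\,dy\,,\qquad
D(u)=\int_{X\times\Sigma}\bigl(\nu_E|\nabla u|^2+u_1\,u\cdot\nabla U\bigr)\,.
$$
By Plancherel's theorem, $D(u)$ is the integral of $D_k(\hat u(k))$ over the wave vectors admitted by $\Lambda$. Let $V$ be the space of real divergence-free fields in $H^1_0(X\times\Sigma)$. Then $D_k\ge0$ on $V_k$ and $D\ge0$ on $V$. Since $\nabla U$ is bounded, we also have on all of $H^1_0$
\begin{equation}\label{eq:Garding}
\|\nabla_k\phi\|^2\le C\bigl(D_k(\phi)+C\|\phi\|^2\bigr)\,,\qquad \|\nabla u\|^2\le C\bigl(D(u)+C\|u\|^2\bigr)\,.
\end{equation}

A {\bf kernel} is a smooth, possibly complex, vector field on $\RR^d\times\Sigma$ that is of Schwartz class in $x$ and vanishes for $y$ outside a compact subset of $\Sigma$. A {\bf test field} is the curl of a kernel. (In two dimensions, it is the rotated gradient of a scalar function with these properties.) For a kernel $\Phi$, we define two functions on $X$ by
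\begin{align*}
T_\Phi u(x)&=\int_{\RR^d\times\Sigma}u(x',y)\cdot\overline{\Phi(x'-x,y)}\,dx'dy\,,\\
B_\Phi u(x)&=\int_{\RR^d\times\Sigma}u(x',y)\cdot\bigl(u(x',y)\cdot\nabla\bigr)\overline{\Phi(x'-x,y)}\,dx'dy\,.
\end{align*}
The Fourier transform of $T_\Phi u$ is $\langle\hat u(k),\hat\Phi(k)\rangle$. With the notation
$$
E(x)=\int_\Sigma|u(x,y)|^2dy\,,\qquad w_\ell(x)=\bigl(1+|x|/\ell\bigr)^{-6}\,,
$$
Schwarz' inequality gives
\begin{equation}\label{eq:kernel}
|T_\Phi u|^2+|B_\Phi u|\le C_\Phi\,w_1*E\,.
\end{equation}
In particular, $\|T_\Phi u\|^2+\|B_\Phi u\|_{L^1(X)}\le C_\Phi\|u\|^2$.

Let $L^\dagger_\nu\Phi=\nu\Delta\Phi+U\partial_1\Phi-\Phi_1\nabla U$. By a {\bf weak solution} of Eq.~(\ref{eq:NS}) we mean a function $u\in L^2_{\rm loc}([0,\infty);V)$ that is weakly continuous in $L^2$ and has the following two properties. First, for every test field $\Phi$ and every $x$, the function $t\mapsto T_\Phi u(x)$ is absolutely continuous, with
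\begin{equation}\label{eq:weak}
\partial_t\,T_\Phi u=T_{L^\dagger_\nu\Phi}\,u+B_\Phi u\,.
\end{equation}
Second, the energy inequality
\begin{equation}\label{eq:energy}
\frac12\|u(t)\|^2+\int_s^t\Bigl(D(u)+(\nu-\nu_E)\|\nabla u\|^2\Bigr)dt'\le\frac12\|u(s)\|^2
\end{equation}
holds for $s=0$ and for almost every $s>0$, and all $t\ge s$. This class contains all strong solutions, and all Leray--Hopf solutions that obey the strong energy inequality. Since test fields carry no net flux, it includes periodic flows at fixed flux as well as at fixed mean pressure gradient.

\section{The critical modes}
\label{sec:critical}

The energy method loses its grip on the {\bf critical modes}, that is, on the spaces
$$
Z_k=\{\phi\in V_k\mid D_k(\phi)=0\}\,.
$$
We collect them in the set $\cK=\{(k,\phi)\mid\phi\in Z_k,\ \|\phi\|=1\}$. We will not need to know where the critical wave vectors lie, or how many there are.

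\begin{lemma}[Compactness]\label{lem:compact}
Let $\phi_n\in H^1_0(\Sigma)$ satisfy $\|\phi_n\|=1$, $\sup D_{k_n}(\phi_n)<\infty$, and $\|\nabla_{k_n}\cdot\phi_n\|\to0$. Then, along a subsequence, $k_n\to k$ and $\phi_n\to\phi$ in $L^2$, where $\phi\in V_k$ and
$$
0\le D_k(\phi)\le\liminf D_{k_n}(\phi_n)\,.
$$
In particular, $\cK$ is compact in $\RR^d\times L^2$, and each $Z_k$ is finite-dimensional.
\end{lemma}

\begin{proof}
By Eq.~(\ref{eq:Garding}), both $k_n$ and $\|\phi_n\|_{H^1}$ are bounded. The claim follows from Rellich's theorem and the weak lower semicontinuity of the Dirichlet integral.
\end{proof}

\begin{lemma}[Almost divergence-free fields]\label{lem:penalty}
For every $\eta>0$ there is a constant $C_\eta$ such that all $v\in H^1_0(\RR^d\times\Sigma)$ satisfy
$$
D(v)\ge-\eta\|v\|^2-C_\eta\|\nabla\cdot v\|^2\,.
$$
\end{lemma}

\begin{proof}
It suffices to prove the inequality for each wave vector, with a uniform constant. If this is impossible, there are $k_n$ and $\phi_n$ with $\|\phi_n\|=1$ and
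$$
D_{k_n}(\phi_n)+n\|\nabla_{k_n}\cdot\phi_n\|^2<-\eta\,.
$$
Since $D_{k_n}(\phi_n)$ is bounded below, the divergences tend to zero. Lemma~\ref{lem:compact} then gives $0\le-\eta$, a contradiction.
\end{proof}

In the pipe, let $\phi^{\rm sym}$ be the average of the vector field $\phi$ over all rotations about the axis. In the channels, set $\phi^{\rm sym}=\phi$.

\begin{lemma}[Long waves]\label{lem:long}
There exist $k_0,c>0$ such that $D_k(\phi)\ge c\|\phi^{\rm sym}\|^2$ for all $|k|\le k_0$ and $\phi\in V_k$.
\end{lemma}

\begin{proof}
In the pipe, $D_k$ and $V_k$ are invariant under rotations, and so
$$
D_k(\phi)=D_k(\phi^{\rm sym})+D_k(\phi-\phi^{\rm sym})\ge D_k(\phi^{\rm sym})\,.
$$
We may therefore assume that $\phi=\phi^{\rm sym}$. Integrating the divergence condition from a wall of the channel, or from the axis of the pipe, shows that the wall-normal (respectively radial) component of $\phi$ has norm at most $C|k|\,\|\phi\|$. Only this component enters $\phi\cdot\nabla U$. Hence $D_k(\phi)\ge(\nu_Ec_P-C|k|)\|\phi\|^2$.
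\end{proof}

Let $L_k$ be the linearization of Eq.~(\ref{eq:NS}) at $\nu=\nu_E$, acting on $H_k$. It is defined by
$$
\langle L_k\phi,f\rangle=-\nu_E\langle\nabla_k\phi,\nabla_kf\rangle-\bigl\langle ik_1U\phi+(\phi\cdot\nabla U)e_1,f\bigr\rangle\qquad(f\in V_k)\,.
$$
For fixed $k$, this is a bounded perturbation of a Stokes operator. It has compact resolvent and generates an analytic semigroup, and $L_k^*$ has the same domain. Moreover $\Re\langle L_k\phi,\phi\rangle=-D_k(\phi)\le0$. Every $\phi\in Z_k$ minimizes $D_k$, and the Euler--Lagrange equation shows that
\begin{equation}\label{eq:EL}
Z_k\subset\Dom(L_k)\,,\qquad(L_k+L_k^*)\phi=0\quad\mbox{for }\phi\in Z_k\,.
\end{equation}

\begin{lemma}[No neutral modes]\label{lem:neutral}
For every $k$, all eigenvalues of $L_k$ have negative real part.
\end{lemma}

\begin{proof}
Suppose that $L_k\phi=i\sigma\phi$ with $\sigma$ real and $\phi\ne0$.

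If $k_1=0$, then $\tilde\phi=\phi-\phi_1e_1$ lies in $V_k$. Testing the equation with $\tilde\phi$ gives $i\sigma\|\tilde\phi\|^2=-\nu_E\|\nabla_k\tilde\phi\|^2$, so $\tilde\phi=0$. Then $\phi\cdot\nabla U=0$, and testing with $\phi$ gives $\phi=0$.

Now let $k_1\ne0$. By elliptic regularity, $\phi$ is smooth up to the boundary. Since $D_k(\phi)=0$, Eq.~(\ref{eq:EL}) yields $(L_k-L_k^*)\phi=2i\sigma\phi$. The viscous terms cancel in this equation, and we obtain, for some smooth function $\pi$,
\begin{equation}\label{eq:skew}
i\omega\phi+\tfrac12(\phi\cdot\nabla U)e_1-\tfrac12\phi_1\nabla U+\nabla_k\pi=0\,,\qquad\mbox{where }\omega=k_1U+\sigma\,.
\end{equation}
Choose a wall where the normal derivative of $U$ is non-zero. Let $s$ be the distance from this wall, denote $d/ds$ by a prime, and let $(\phi_1,\phi_\tau,\phi_s)$ be the streamwise, spanwise (or azimuthal) and normal components of $\phi$. In the pipe, we use the rotational symmetry to choose $\phi$ with a single azimuthal wave number $l$, and we set $h=1-s$. In the channel, we set $l=k_2$ and $h=1$. In two dimensions, $l=0$, $h=1$ and $\phi_\tau=0$. Eq.~(\ref{eq:skew}) and the divergence condition become
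\begin{align}
i\omega\phi_1+\tfrac12U'\phi_s+ik_1\pi&=0\,,& i\omega\phi_\tau+il\pi/h&=0\,,\label{eq:tan}\\
i\omega\phi_s-\tfrac12U'\phi_1+\pi'&=0\,,& ik_1\phi_1+il\phi_\tau/h+(h\phi_s)'/h&=0\,.\label{eq:normal}
\end{align}

We claim that $\phi$ vanishes only to finite order at $s=0$. Indeed, the eigenvalue problem $L_k\phi=i\sigma\phi$, with its pressure $p$, is a linear first order system for $(\phi_1,\phi_1',\phi_\tau,\phi_\tau',\phi_s,p)$, whose coefficients are smooth away from the axis. If all derivatives of $\phi$ vanished at the wall, the streamwise equation would give $k_1p(0)=0$. The initial values would then all be zero, and so would $\phi$.

Let $j\ge1$ be the order of vanishing. By the divergence condition, $\phi_s$ vanishes to higher order, so that
$$
(\phi_1,\phi_\tau)=(a_1,a_\tau)s^j+O(s^{j+1})\qquad\mbox{with }(a_1,a_\tau)\ne0\,.
$$
The first equation in (\ref{eq:tan}) gives $\pi(0)=0$. We then find from Eq.~(\ref{eq:normal}) that
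$$
\phi_s=-i\,\frac{k_1a_1+la_\tau}{j+1}\,s^{j+1}+O(s^{j+2})\,,\qquad \pi=\frac{U'(0)a_1}{2(j+1)}\,s^{j+1}+O(s^{j+2})\,.
$$
Insert these expansions into Eq.~(\ref{eq:tan}). The terms of order $s^j$ force $\omega(0)=0$, and hence $\omega=k_1U'(0)s+O(s^2)$. After division by $iU'(0)$, the terms of order $s^{j+1}$ read
$$
k_1a_1-\frac{l}{2(j+1)}\,a_\tau=0\,,\qquad\frac{l}{2(j+1)}\,a_1+k_1a_\tau=0\,.
$$
The determinant of this system is at least $k_1^2>0$, which contradicts $(a_1,a_\tau)\ne0$.
\end{proof}

\section{Restriction to finite dimensions}
\label{sec:finite}

We now convert the solutions of Lyapunov's equation for the operators $L_k$ into finitely many test fields.

\begin{proposition}[Local form of Lyapunov's equation]\label{prop:finite}
There exist test fields $\Phi_1,\dots,\Phi_N$ such that for every $u\in V$
\begin{equation}\label{eq:finite}
2\Re\sum_{j=1}^N\int_X\bigl(T_{L^\dagger_{\nu_E}\Phi_j}u\bigr)\,\overline{T_{\Phi_j}u}\;dx\le-\|u\|^2+CD(u)\,.
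\end{equation}
\end{proposition}

\begin{proof}
Write $L_k^\dagger$ for the action of $L^\dagger_{\nu_E}$ on the wave vector $k$. Given test fields $\Phi_j$, set
$$
q(k,\phi)=2\Re\sum_j\bigl\langle\phi,L^\dagger_k\hat\Phi_j(k)\bigr\rangle\overline{\bigl\langle\phi,\hat\Phi_j(k)\bigr\rangle}\,.
$$
This function is continuous on $\RR^d\times L^2$ and bounded by $C\|\phi\|^2$. It is enough to arrange that $q<0$ on $\cK$. Indeed, since $\cK$ is compact, we can then multiply the $\Phi_j$ by a constant to make $q\le-2$ on $\cK$. If there were unit vectors $\phi_n\in V_{k_n}$ with $q(k_n,\phi_n)+1>nD_{k_n}(\phi_n)$, Lemma~\ref{lem:compact} would produce a point of $\cK$ where $q\ge-1$. Thus $q(k,\phi)\le-\|\phi\|^2+CD_k(\phi)$ for all $k$ and all $\phi\in V_k$, and Eq.~(\ref{eq:finite}) follows from Plancherel's theorem.

Fix a wave vector $k_*$ with $Z_{k_*}\ne\{0\}$. By Lemma~\ref{lem:neutral} and Eq.~(\ref{eq:EL}), we can apply Lemma~\ref{lem:compress} to $L_{k_*}$ and $Z_{k_*}$. This gives vectors $f_j$ in $Y=Z_{k_*}+L_{k_*}Z_{k_*}$.

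Each $f_j$ is an $L^2$-limit of fields $\nabla_{k_*}\times A$ with $A\in C_c^\infty(\Sigma)$. To see this, let $g$ be orthogonal to all such fields, so that $\nabla_{k_*}\times g=0$. We must show that $g\perp Y$. If $k_*\ne0$, then $g$ is a gradient $\nabla_{k_*}p$, which is orthogonal to $H_{k_*}$. If $k_*=0$, Lemma~\ref{lem:long} shows that we are in the pipe, and that the elements of $Z_0$ have no symmetric part. The same holds for $Y$, because $L_0$ commutes with rotations. In this case $g$ is the sum of a gradient and a constant multiple of $e_1$, and again $g\perp Y$.

Since $Z_{k_*}$ is finite-dimensional, we can therefore choose $A_j\in C_c^\infty(\Sigma)$ such that
$$
q_*(k,\phi)=2\Re\sum_j\bigl\langle\phi,L_k^\dagger(\nabla_k\times A_j)\bigr\rangle\overline{\bigl\langle\phi,\nabla_k\times A_j\bigr\rangle}
$$
is negative for $k=k_*$ and $0\ne\phi\in Z_{k_*}$. Here we have used that $\langle\phi,L^\dagger_kf\rangle=\langle L_k\phi,f\rangle$ for smooth compactly supported $f\in V_k$. By continuity and the compactness of $\cK$, we have $q_*<0$ at all points of $\cK$ whose wave vector lies in some neighborhood of $k_*$.

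Finitely many of these neighborhoods cover the critical wave vectors. Choose real functions $g_*\in C_c^\infty(\RR^d)$, one supported in each neighborhood, that have no common zero among the critical wave vectors. Let the $\Phi$'s be the test fields with Fourier transforms $g_*(k)\,\nabla_k\times A_j$. Then $q=\sum g_*^2q_*<0$ on $\cK$.
\end{proof}

\section{Estimates for the mean flow}
\label{sec:mean}

A critical mode draws energy from the shear, and its Reynolds stress must therefore distort the mean profile. In this section we prove a version of this statement that holds locally in $x$. We begin with a compactly supported substitute for $U$.

\begin{lemma}[Background profile]\label{lem:profile}
There exists $\psi\in C_c^\infty(\Sigma)$, radial in the case of the pipe, such that $\int_\Sigma\psi\,dy=0$ and
$$
\Bigl|\int_\Sigma v_1\,v\cdot\nabla(\psi-U)\,dy\Bigr|\le\frac{\nu_E}{2}\int_\Sigma|\nabla_yv|^2dy\qquad\mbox{for all }v\in H^1_0(\Sigma)\,.
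$$
\end{lemma}

\begin{proof}
Let $0\le g\le1$ be a smooth function of the distance to $\partial\Sigma$ that vanishes up to distance $h$, equals $1$ beyond distance $2h$, and satisfies $|\nabla g|\le C/h$. Set $\psi=g\,(U-c)$, where the constant $c$, with $|c|\le\max|U|$, is chosen to make the mean vanish. Then $\nabla(\psi-U)$ is bounded by $C/h$ and supported in the wall layer of width $2h$. The integral of $|v|^2$ over this layer is at most $Ch^2\int|\nabla_yv|^2$. Choose $h$ small.
\end{proof}

Fix a real even Schwartz function $\zeta$ on $\RR^d$ with $\int\zeta^2=1$, whose Fourier transform is supported in the unit ball. For a length $\ell\ge1$, set
$$
\chi(x)=\ell^{-d}\zeta(x/\ell)^2\,.
$$
The next lemma rests on the IMS localization formula, see \cite{CFKS}.

\begin{lemma}[Localization]\label{lem:IMS}
For every $\eta>0$, the following holds when $\ell$ is sufficiently large. If $\beta:X\to[0,1]$ is measurable and $u\in V$, then
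$$
\int_{X\times\Sigma}(\chi*\beta)\bigl(\nu_E|\nabla u|^2+u_1\,u\cdot\nabla U\bigr)\le D(u)+\eta\|u\|^2\,.
$$
\end{lemma}

\begin{proof}
Let $\zeta_x(x')=\ell^{-d/2}\zeta((x'-x)/\ell)$, and
$$
G(x)=\int_{\RR^d\times\Sigma}\zeta_x^2\bigl(\nu_E|\nabla u|^2+u_1\,u\cdot\nabla U\bigr)\,.
$$
The left hand side of the claim equals $\int_X\beta G$, while $\int_XG=D(u)$. An integration by parts gives $G(x)=D(\zeta_xu)+\nu_E\int\zeta_x\Delta\zeta_x|u|^2$, where $D$ is evaluated on $\RR^d\times\Sigma$. Since $\nabla\cdot(\zeta_xu)=u\cdot\nabla\zeta_x$, Lemma~\ref{lem:penalty} shows that $G\ge-G_0$, where
$$
G_0(x)=\int_{\RR^d\times\Sigma}\Bigl(\frac\eta2\zeta_x^2+C_{\eta/2}|\nabla\zeta_x|^2+\nu_E|\zeta_x\Delta\zeta_x|\Bigr)|u|^2\ \ge0\,.
$$
For large $\ell$, we have $\int_XG_0\le\bigl(\eta/2+O(\ell^{-2})\bigr)\|u\|^2\le\eta\|u\|^2$. We conclude with
$$
\int_X\beta G=D(u)-\int_X(1-\beta)G\le D(u)+\int_XG_0\,.
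$$
\end{proof}

Because $\psi$ has mean zero, there is a smooth, compactly supported vector field $\Psi$ on $\Sigma$ with $\nabla_y\cdot\Psi=\psi$. In the pipe we take $\Psi$ to be radial. Then
$$
W(x,y)=\chi(x)\psi(y)e_1-\partial_1\chi(x)\,\Psi(y)
$$
is a real test field. Its potential has length $\chi|\Psi|$ and points in the spanwise (or azimuthal) direction. We call $T_Wu$ the {\bf local mean flow}.

\begin{proposition}[Reynolds stress]\label{prop:stress}
Let $c_0=\nu_Ec_P/2$ and $\eta>0$. If $\ell$ is sufficiently large, then for all $u\in V$ and all measurable $\beta:X\to[0,1]$,
\begin{equation}\label{eq:stress}
\int_X\beta\,B_Wu\,dx\le-c_0\int_X(\chi*\beta)\,E\,dx+D(u)+\eta\|u\|^2\,.
\end{equation}
Furthermore, for $0<\nu\le2\nu_E$,
\begin{equation}\label{eq:mean-small}
\|T_Wu\|^2+\|T_{L^\dagger_\nu W}u\|^2\le CD(u)\,.
\end{equation}
\end{proposition}

\begin{proof}
All terms of $\nabla W$ except for $\chi\nabla\psi\otimes e_1$ contain a derivative of $\chi$, and these derivatives have $L^1$-norm $O(1/\ell)$. Hence
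$$
\int_X\beta\,B_Wu\,dx\le\int_{X\times\Sigma}(\chi*\beta)\,u_1\,u\cdot\nabla\psi+\frac C\ell\|u\|^2\,.
$$
For almost every $x$, Lemma~\ref{lem:profile} and Poincar\'e's inequality give
$$
\int_\Sigma u_1\,u\cdot\nabla\psi\,dy\le\int_\Sigma\bigl(\nu_E|\nabla u|^2+u_1\,u\cdot\nabla U\bigr)dy-c_0E(x)\,.
$$
We multiply by $\chi*\beta\ge0$, integrate, and apply Lemma~\ref{lem:IMS} with $\eta/2$. This proves Eq.~(\ref{eq:stress}).

The Fourier transforms of $W$ and $L^\dagger_\nu W$ are supported in $|k|\le2/\ell$, and in the pipe both fields are rotationally symmetric. For $\ell\ge2/k_0$, the left hand side of Eq.~(\ref{eq:mean-small}) thus involves only $\hat u(k)^{\rm sym}$ for $|k|\le k_0$. The bound follows from Lemma~\ref{lem:long}.
\end{proof}

\section{The Lyapunov functional}
\label{sec:functional}

Let $\Phi_1,\dots,\Phi_N$ be the test fields from Proposition~\ref{prop:finite}. For a weak solution $u$, set
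$$
\xi=(T_{\Phi_j}u)_{j}\,,\qquad m=T_Wu\,.
$$
By Eq.~(\ref{eq:weak}), their time derivatives split into linear and quadratic parts,
$$
\partial_t\xi=\lambda+n\,,\qquad\partial_tm=\mu+B_Wu\,,
$$
where $\lambda_j=T_{L^\dagger_\nu\Phi_j}u$, $n_j=B_{\Phi_j}u$, and $\mu=T_{L^\dagger_\nu W}u$. We measure the local amplitude by
$$
\rho=\bigl(w_\ell*|\xi|^2\bigr)^{1/2}\,,\qquad a=(m^2+\rho^2)^{1/2}\,.
$$
Given $a_1,\eps>0$, choose a smooth function $\theta:[0,\infty)\to[0,1]$ such that
\begin{equation}\label{eq:theta}
\theta(a)=0\ \mbox{ for }a\le a_0:=a_1e^{-2/\eps}\,,\qquad\theta(a)=1\ \mbox{ for }a\ge a_1\,,\qquad|a\,\theta'(a)|\le\eps\,.
\end{equation}
A slowly varying function of $\log a$ will do. The correction term in Eq.~(\ref{eq:V}) is $F=F_1+MF_2$, where
$$
F_1=\int_X\Bigl(2\sqrt{1+|\xi|^2}-2\Bigr)dx\,,\qquad F_2=\int_X\theta(a)\,m\,dx\,.
$$

\begin{lemma}[The correction term]\label{lem:F}
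The parameters $a_1$, $M$, $\ell$, $\eps$ and constants $C_2,\delta_1>0$ can be chosen so that the following holds. Along every weak solution with $|\nu-\nu_E|\le\delta_1$, the function $F$ is absolutely continuous in time, and
$$
|F|\le C_2\|u\|^2\,,\qquad\frac{dF}{dt}\le-\frac14\|u\|^2+C_2D(u)\,.
$$
\end{lemma}

\begin{proof}
The parameters will be fixed in the order in which they are listed. We always assume that $\delta_1\le\nu_E/2$. The bound on $|F|$ follows from $F_1\le\|\xi\|^2$ and $\theta(a)\le a/a_0$, together with Eq.~(\ref{eq:kernel}). For each $x$, the two integrands are locally Lipschitz in $t$. The estimates below show that their time derivatives are integrable over $X$, locally uniformly in $t$. By Fubini's theorem, $F$ is absolutely continuous and may be differentiated under the integral sign.

We start with
$$
\frac{dF_1}{dt}=\int_X\frac{2\Re\,\bar\xi\cdot(\lambda+n)}{\sqrt{1+|\xi|^2}}\,dx\,.
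$$
Both $1-(1+|\xi|^2)^{-1/2}$ and $|\xi|(1+|\xi|^2)^{-1/2}$ are bounded by $\min(1,|\xi|)$. By Eq.~(\ref{eq:kernel}), we also have $|\xi||\lambda|+|n|\le Cw_1*E$. Therefore
$$
\frac{dF_1}{dt}\le2\Re\int_X\bar\xi\cdot\lambda\,dx+C\int_X\bigl(w_1*\min(1,|\xi|)\bigr)E\,dx\,.
$$
The first term differs from the left hand side of Eq.~(\ref{eq:finite}) by at most $C|\nu-\nu_E|\,\|u\|^2$. In the second term, Schwarz' inequality and $w_1\le w_\ell$ give $w_1*\min(1,|\xi|)\le C\min(1,\rho)$. For small $\delta_1$, we obtain
$$
\frac{dF_1}{dt}\le-\frac34\|u\|^2+C_1D(u)+C_1\int_X\min(1,\rho)\,E\,dx\,,
$$
where {\em $C_1$ does not depend on $\ell$}.

Set $\rho_0=1/(4C_1)$ and $a_1=\rho_0/8$, and write $b=\chi*\theta(a)$. If $|x-x'|\le\ell$, then $w_\ell(x-z)\ge2^{-6}w_\ell(x'-z)$ for all $z$, and hence $\rho(x)\ge\rho(x')/8$. Thus $\rho(x')>\rho_0$ implies that $\theta(a)=1$ on the ball of radius $\ell$ about $x'$, and consequently
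$$
b(x')\ge c_1:=\int_{|z|\le1}\zeta(z)^2dz\,.
$$
The constant $c_1$ is positive because $\zeta$ is real analytic. It follows that $\min(1,\rho)\le\rho_0+b/c_1$ everywhere. With $M=C_1/(c_0c_1)$, we arrive at
\begin{equation}\label{eq:F1}
\frac{dF_1}{dt}\le-\frac12\|u\|^2+C_1D(u)+Mc_0\int_XbE\,dx\,.
\end{equation}
Since $M$ is independent of $\ell$, we may now set $\eta=1/(12M)$ and fix $\ell$ so large that Proposition~\ref{prop:stress} applies.

Next we differentiate $F_2$:
\begin{equation}\label{eq:dF2}
\frac{dF_2}{dt}=\int_X\theta(a)\,B_Wu\,dx+\int_X\theta(a)\,\mu\,dx+\int_X\theta'(a)\,m\,\partial_ta\,dx\,.
\end{equation}
Where $a>0$, Schwarz' inequality gives $|\partial_ta|\le I_1+I_2$ with
$$
I_1=|\mu|+\bigl(w_\ell*|\lambda|^2\bigr)^{1/2}\,,\qquad I_2=|B_Wu|+\bigl(w_\ell*|n|^2\bigr)^{1/2}\,.
$$
We claim that
\begin{equation}\label{eq:I12}
\|a\|+\|I_1\|\le C_\ell\|u\|\,,\qquad\|I_2\|_{L^1(X)}\le C_\ell\|u\|^2\,.
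\end{equation}
All terms except the last term of $I_2$ are covered by Eq.~(\ref{eq:kernel}) and Young's inequality. For that term, we use $|n|\le Cw_1*E$ and Minkowski's inequality to obtain
$$
\bigl(w_\ell*|n|^2\bigr)^{1/2}\le C\,(w_\ell*w_1^2)^{1/2}*E\le C\,w_\ell^{1/2}*E\,.
$$
The second step holds because $w_\ell(x-z)\le w_\ell(x)(1+|z|)^6$. Since $w_\ell^{1/2}$ is integrable for $d\le2$, the claim follows.

By Eq.~(\ref{eq:theta}) and $|m|\le a$, we have the three bounds
$$
\theta(a)\le\frac a{a_0}\,,\qquad|\theta'(a)m|\le\frac{\eps|m|}{a_0}\,,\qquad|\theta'(a)m|\le\eps\,.
$$
We pair them with $\mu$, $I_1$ and $I_2$, respectively. The last two integrals in Eq.~(\ref{eq:dF2}) are then at most
$$
\frac1{a_0}\|a\|\,\|\mu\|+\frac\eps{a_0}\|m\|\,\|I_1\|+\eps\|I_2\|_{L^1}\le C_{\ell,\eps}\|u\|\,D(u)^{1/2}+\eps C_\ell\|u\|^2\,,
$$
by Eqs.~(\ref{eq:mean-small}) and (\ref{eq:I12}). Choose $\eps=\eta/C_\ell$. We bound the first term on the right by $\eta\|u\|^2+CD(u)$, and apply Eq.~(\ref{eq:stress}) with $\beta=\theta(a)$ to the first integral in Eq.~(\ref{eq:dF2}). The result is
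$$
\frac{dF_2}{dt}\le-c_0\int_XbE\,dx+3\eta\|u\|^2+CD(u)\,.
$$
Multiply by $M$ and add Eq.~(\ref{eq:F1}). The terms containing $b$ cancel, and $3M\eta=\frac14$.
\end{proof}

We can now prove Eq.~(\ref{eq:main}).

\begin{proposition}[Global stability beyond $R_E$]\label{prop:main}
Let $U$ be a smooth profile in the channel, the pipe, or the two-dimensional channel. Assume that $U$ is radial in the case of the pipe, and that its normal derivative is non-zero on at least one wall. There exist $\delta,\gamma>0$, depending only on $\Sigma$, $d$ and $U$, with the following property. For every $0<R\le R_E+\delta$ and every discrete subgroup $\Lambda\subset\RR^d$, all weak solutions of Eq.~(\ref{eq:NS}) on $(\RR^d/\Lambda)\times\Sigma$ satisfy
$$
\|u(t)\|^2\le3e^{-\gamma t}\|u(0)\|^2\qquad(t\ge0)\,.
$$
\end{proposition}

\begin{proof}
Let $\eps_0=1/(4C_2)$ and ${\cal V}=\frac12\|u\|^2+\eps_0F$. By Lemma~\ref{lem:F},
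$$
\tfrac14\|u\|^2\le{\cal V}\le\tfrac34\|u\|^2\,.
$$
By Eq.~(\ref{eq:Garding}), there exists $0<\delta_2\le\delta_1$ such that
$$
|\nu-\nu_E|\,\|\nabla u\|^2\le\frac12D(u)+\frac{\eps_0}8\|u\|^2\qquad\mbox{for }|\nu-\nu_E|\le\delta_2\,.
$$
For these values of $\nu$, we combine Eq.~(\ref{eq:energy}) with Lemma~\ref{lem:F} and find that
$$
{\cal V}(t)-{\cal V}(s)\le-\int_s^t\Bigl(\frac14D(u)+\frac{\eps_0}8\|u\|^2\Bigr)dt'\le-\frac{\eps_0}6\int_s^t{\cal V}\,dt'
$$
for $s=0$ and almost every $s>0$, and all $t\ge s$. Hence $\frac{d}{dt}{\cal V}\le-\frac{\eps_0}{6}{\cal V}$ in the sense of distributions, and ${\cal V}(t)\le e^{-\eps_0t/6}{\cal V}(0)$ for almost every $t$. Since ${\cal V}(t)\le{\cal V}(s)$ for almost every $s<t$, the bound extends to all $t$. This gives the claim for $|\nu-\nu_E|\le\delta_2$.

For $\nu\ge\nu_E+\delta_2$, Eq.~(\ref{eq:energy}) alone gives $\|u(t)\|^2\le e^{-2c_P\delta_2t}\|u(0)\|^2$ in the same way. We complete the proof by setting $\delta=(\nu_E-\delta_2)^{-1}-R_E$ and $\gamma=\min(\eps_0/6,2c_P\delta_2)$.
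\end{proof}

\section{Examples}
\label{sec:examples}

The table lists the classical energy thresholds \cite{Orr,Joseph,Busse69,JosephCarmi,JosephBook}, in the normalization of Eq.~(\ref{eq:NS}). These numerical values are quoted for orientation and play no role in the proof.

\begin{center}
\begin{tabular}{lccc}
Flow & $U$ & $R_E$ in three dimensions & $R_E$ in two dimensions\\ \hline
Plane Couette & $y$ & $20.66$ & $44.3$\\
Plane Poiseuille & $1-y^2$ & $49.60$ & $87.6$\\
Pipe & $1-|y|^2$ & $81.49$ & --
\end{tabular}
\end{center}

In each of the five cases, Proposition~\ref{prop:main} provides an interval $R_E<R\le R_E+\delta$ on which the energy of suitable perturbations initially grows, and yet all perturbations decay. On this interval, no periodic box of any size supports a steady state, traveling wave or time-periodic flow other than the laminar one. By comparison, numerical computations find such states in plane Couette flow at $R\approx127.7$ \cite{Waleffe} and in pipe flow at $R\approx773$ \cite{PK}.

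Lemma~\ref{lem:neutral} is the only step that depends on the precise form of the skew-symmetric part of the linearization, and it cannot be omitted. If the channel rotates about the spanwise axis, a Coriolis term is added to Eq.~(\ref{eq:NS}). This leaves $D$ unchanged, and our proof applies whenever no $L_k$ has an eigenvalue on the imaginary axis. For plane Couette flow, however, one rotation rate makes $L_k$ self-adjoint for $k_1=0$. Since the energy threshold of this flow is attained at $k_1=0$ \cite{Busse72}, it then coincides with the threshold of linear instability.

It remains open how large $\delta$ can be taken. To obtain a number, one would have to compute the constants in Lemma~\ref{lem:penalty} and Proposition~\ref{prop:finite}, which come from eigenvalue problems for ordinary differential equations. The logarithmic cutoff in Eq.~(\ref{eq:theta}) is wasteful. A useful bound will probably require optimizing the integrand in Eq.~(\ref{eq:V}) numerically, in the spirit of \cite{GC,FGC}.

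\begin{thebibliography}{99}

\bibitem{BC} A. Burchard and M. Chugunova, ``On computing the instability index of a non-selfadjoint differential operator associated with coating and rimming flows'', arXiv:0905.1834 (2009)

\bibitem{Busse69} F. H. Busse, ``Bounds on the transport of mass and momentum by turbulent flow between parallel plates'', Z. Angew. Math. Phys. {\bf 20}, 1--14 (1969)

\bibitem{Busse72} F. H. Busse, ``A property of the energy stability limit for plane parallel shear flow'', Arch. Rational Mech. Anal. {\bf 47}, 28--35 (1972)

\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, {\em Schr\"odinger Operators}, Springer (1987)

\bibitem{Datko} R. Datko, ``Extending a theorem of A. M. Liapunov to Hilbert space'', J. Math. Anal. Appl. {\bf 32}, 610--616 (1970)

\bibitem{DC} C. R. Doering and P. Constantin, ``Energy dissipation in shear driven turbulence'', Phys. Rev. Lett. {\bf 69}, 1648--1651 (1992)

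\bibitem{FGC} F. Fuentes, D. Goluskin and S. Chernyshenko, ``Global stability of fluid flows despite transient growth of energy'', Phys. Rev. Lett. {\bf 128}, 204502 (2022)

\bibitem{GaldiPadula} G. P. Galdi and M. Padula, ``A new approach to energy theory in the stability of fluid motion'', Arch. Rational Mech. Anal. {\bf 110}, 187--286 (1990)

\bibitem{GC} P. J. Goulart and S. Chernyshenko, ``Global stability analysis of fluid flows using sum-of-squares'', Physica D {\bf 241}, 692--704 (2012)

\bibitem{Hopf} E. Hopf, ``Ein allgemeiner Endlichkeitssatz der Hydrodynamik'', Math. Ann. {\bf 117}, 764--775 (1941)

\bibitem{Huang} D. Huang, S. Chernyshenko, P. Goulart, D. Lasagna, O. Tutty and F. Fuentes, ``Sum-of-squares of polynomials approach to nonlinear stability of fluid flows: an example of application'', Proc. R. Soc. A {\bf 471}, 20150622 (2015)

\bibitem{Joseph} D. D. Joseph, ``Nonlinear stability of the Boussinesq equations by the method of energy'', Arch. Rational Mech. Anal. {\bf 22}, 163--184 (1966)

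\bibitem{JosephBook} D. D. Joseph, {\em Stability of Fluid Motions I, II}, Springer (1976)

\bibitem{JosephCarmi} D. D. Joseph and S. Carmi, ``Stability of Poiseuille flow in pipes, annuli, and channels'', Quart. Appl. Math. {\bf 26}, 575--599 (1969)

\bibitem{KTW} R. Kaiser, A. Tilgner and W. von Wahl, ``A generalized energy functional for plane Couette flow'', SIAM J. Math. Anal. {\bf 37}, 438--454 (2005)

\bibitem{Nagata} M. Nagata, ``Three-dimensional finite-amplitude solutions in plane Couette flow: bifurcation from infinity'', J. Fluid Mech. {\bf 217}, 519--527 (1990)

\bibitem{Orr} W. M'F. Orr, ``The stability or instability of the steady motions of a perfect liquid and of a viscous liquid. Part II'', Proc. Roy. Irish Acad. A {\bf 27}, 69--138 (1907)

\bibitem{PK} C. C. T. Pringle and R. R. Kerswell, ``Asymmetric, helical, and mirror-symmetric traveling waves in pipe flow'', Phys. Rev. Lett. {\bf 99}, 074502 (2007)

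\bibitem{Reynolds} O. Reynolds, ``On the dynamical theory of incompressible viscous fluids and the determination of the criterion'', Phil. Trans. Roy. Soc. A {\bf 186}, 123--164 (1895)

\bibitem{Romanov} V. A. Romanov, ``Stability of plane-parallel Couette flow'', Funct. Anal. Appl. {\bf 7}, 137--146 (1973)

\bibitem{Serrin} J. Serrin, ``On the stability of viscous fluid motions'', Arch. Rational Mech. Anal. {\bf 3}, 1--13 (1959)

\bibitem{Taussky} O. Taussky, ``A generalization of a theorem of Lyapunov'', J. Soc. Indust. Appl. Math. {\bf 9}, 640--643 (1961)

\bibitem{Villani} C. Villani, {\em Hypocoercivity}, Mem. Amer. Math. Soc. {\bf 202}, no. 950 (2009)

\bibitem{Waleffe} F. Waleffe, ``Homotopy of exact coherent structures in plane shear flows'', Phys. Fluids {\bf 15}, 1517--1534 (2003)

\end{thebibliography}
\end{document}
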